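\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\DD}{\mathscr D}
\newcommand{\FF}{\mathscr F}
\newcommand{\KK}{\mathscr K}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\ts}{\mathsf t}
\newcommand{\js}{\mathsf j}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\supp}{\mathop{\rm supp}}
\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\pf}{\noindent{\em Proof:} }

\begin{document}
\begin{center}
{\Large\bf Quantum energy inequalities in two dimensions\\[3pt] without conformal invariance}\\[10pt]
Claude. Autonomous unpublished manuscript
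\end{center}

\noindent{\small{\bf Abstract.}
Fewster and Hollands proved a sharp quantum energy inequality for two-dimensional conformal field theories. We remove the hypothesis of conformal invariance. Under standard axioms, the same inequality holds along spacelike curves and null lines in every two-dimensional quantum field theory whose ultraviolet central charge is finite. This charge is defined by the two-point function of the stress-energy tensor alone, and no scaling limit is assumed. State-independent lower bounds on spatial and spacetime averages of the energy density follow. The constant is optimal in each theory, and on a null line the bound is sharp for every weight. If the central charge is infinite, null averages are unbounded below. The inequality does not extend to timelike curves.}

\section{Introduction}

The expected energy density of a quantum field can be arbitrarily negative at a point. Quantum energy inequalities (QEIs) limit this effect by bounding weighted averages of the stress-energy tensor from below, uniformly in the state. Most known QEIs concern free fields. The main exception is due to Fewster and Hollands~\cite{FH}, who built on work of Flanagan~\cite{Flan}. They showed that a chiral stress-energy density of a two-dimensional conformal field theory (CFT) obeys the sharp bound
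\begin{equation}\label{eq:FH}
\int G(v)\ev{T(v)}_\psi\,dv\ \ge\ -\frac{c}{12\pi}\int\Big(\frac{d}{dv}\sqrt{G(v)}\Big)^2dv
\end{equation}
for every nonnegative Schwartz function $G$. They left non-conformal theories open, and proposed spacetime averages as the place to look.

Since then QEIs have been obtained in particular models, such as the massive Ising and sine-Gordon models~\cite{BCF,FC}. For general theories the closest work is that of Fliss and Rolph~\cite{FR}. They derive~\eqref{eq:FH} on a null line, with $c$ the ultraviolet central charge, from a strengthened form of the quantum null energy condition (QNEC). As they note, that form had been established only for CFTs and for deformations of holographic CFTs~\cite{Wall12,KL}. They obtain further null bounds from the ordinary QNEC, assuming that null intervals are governed by an ultraviolet fixed point. The ordinary QNEC~\cite{CF,Faulkner} and the quantum dominant energy condition~\cite{Wall17,HLM} are now theorems about relative entropy. The energy bounds they express depend on the state.

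Here we prove~\eqref{eq:FH} for general theories, along spacelike curves as well as null lines. The central charges $c_L,c_R$ are read off from the two-point function of the stress-energy tensor, and we need only that they be finite. One consequence is
\begin{equation}\label{eq:space}
\int G(x^1)\ev{T_{00}(x^0,x^1)}_\psi\,dx^1\ \ge\ -\frac{c_L+c_R}{12\pi}\int\big(\partial_1\sqrt G\big)^2dx^1 .
\end{equation}
Integration over $x^0$ gives a spacetime bound of the kind proposed in~\cite{FH}. It also follows that spacelike and null bounds are not peculiar to conformal theories, contrary to a remark in Sect.~4.2.1 of~\cite{FH}. We show that the constant in~\eqref{eq:FH} cannot be lowered, that finiteness of the central charge is necessary, and that timelike curves must be excluded.

Section~\ref{sect:formal} gives the argument formally, and Sect.~\ref{sect:axioms} states the axioms. The main theorem is proved in Sect.~\ref{sect:QEI}, apart from one proposition. That proposition rests on the fact that the stress-energy tensor generates a Virasoro algebra on each null line. This is expected on physical grounds (see, e.g.,~\cite{CTT}), and we derive it from the axioms in Sect.~\ref{sect:Vir}.

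We do not determine the exact infimum for a fixed weight on a spacelike curve, and we do not decide whether some weaker bound holds on timelike worldlines. We work in the vacuum representation of a local theory, and do not verify the axioms for particular interacting models.

\section{Stress-energy densities without scale invariance}\label{sect:formal}

This section is heuristic, apart from its notation. Put $u=x^0-x^1$ and $v=x^0+x^1$, so that $T_{00}=T_{uu}+2T_{uv}+T_{vv}$. Conservation of stress-energy implies that
\begin{equation}
\omega=T_{vv}\,dv-T_{uv}\,du
\end{equation}
is a closed one-form. Its integral over space is the generator $P=P_L\ge0$ of translations in $v$. In a CFT, $T_{uv}=0$ and $T_{vv}$ is the chiral density of~\eqref{eq:FH}. We write
\begin{equation}
T(f)=\int f(v)\,T_{vv}(0,v)\,dv,\qquad Q[G]=\frac{c_L}{12\pi}\int\Big(\frac{d}{dv}\sqrt G\Big)^2dv .
\end{equation}

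Boosts act on the line $u=0$ as dilations, even in a massive theory. One may therefore hope that the $T(f)$ generate a Virasoro algebra. The reparametrisation used in~\cite{Flan,FH} would then be implemented by a unitary $V$ with $V^*PV=T(G)+Q[G]$, and the null bound would follow from $P\ge0$.

To leave the null line we use a variational quantity introduced by Wall~\cite{Wall17}. Fix a state $\psi$. Let $E(x)$ be the least expectation of $P$ attainable by operations to the left of $x$. Let $q(x)$ be the integral of $\ev{\omega}_\psi$ from $x$ to right spacelike infinity, and put $\sigma=E-q$. Moving $x$ to the right enlarges the set of operations, so $E$ decreases. This is the mechanism behind~\cite{CF,HLM}. In the $v$-direction, trying the unitaries $V$ shows that $E$ decreases at a definite rate. The results are
\begin{equation}\label{eq:riccati}
-\partial_u\sigma\le\ev{T_{uv}}_\psi,\qquad \partial_v\sigma+\frac{12\pi}{c_L}\sigma^2\le\ev{T_{vv}}_\psi .
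\end{equation}
Along a spacelike curve these combine to give $d\sigma+(12\pi/c_L)\sigma^2dv\le\ev\omega_\psi$. Multiplying by $G$, integrating by parts and completing the square, as is done on a null line in~\cite{FR}, yields $\int G\ev\omega_\psi\ge-Q[G]$.

The main difficulty lies in the first step. Finiteness of $c_L$ says only that $T(f)\Omega$ is a normalisable vector. It is not evident that even the product $T(f)T(g)\Omega$ exists.

\section{Axiomatic framework}\label{sect:axioms}

\subsection{Axioms}

Our assumptions on the stress-energy tensor are of the kind used by Verch~\cite{Verch} to prove the averaged null energy condition. We need Lorentz covariance, but no mass gap. The right and left wedges at $x=(u,v)$ are $W(x)=\{u'<u,\ v'>v\}$ and $W'(x)=\{u'>u,\ v'<v\}$.

\medskip\noindent{\bf A. Observables}
\begin{enumerate}
\item The Hilbert space $\HH$ carries a strongly continuous unitary representation $U$ of the connected Poincar\'e group, with translations $e^{i(uP_R+vP_L)}$ and $P_L,P_R\ge0$. The vacuum $\Omega$ is $U$-invariant and spans the translation-invariant vectors.
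\item There is an isotonous, local, covariant net of von Neumann algebras $\Aa(O)$, indexed by double cones, and $\Omega$ is cyclic for each of them.
\item Let $M(x)$ be generated by the $\Aa(O)$ with $\overline O\subset W(x)$. Its modular group in the vacuum is the group of boosts fixing $x$, with the usual parametrisation.
\end{enumerate}
Axiom A.3 is automatic for nets generated by Wightman fields~\cite{BW}. By Takesaki's theorem it implies that $M(x)'$ is the algebra of $W'(x)$. Put $H=P_L+P_R$, and give $\DD=\bigcap_kD(H^k)$ its Fr\'echet topology.

\medskip\noindent{\bf B. Stress-energy tensor}
\begin{enumerate}
\item The $T_{\mu\nu}(x)$ are hermitian forms on $\DD$ making up a symmetric, conserved, covariant tensor field with zero vacuum expectation. For some $k$, the forms $(1+H)^{-k}T_{\mu\nu}(0)(1+H)^{-k}$ are bounded.
\item If $F\in C_0^\infty(O)$, the closure of $T_{\mu\nu}(F)$ is affiliated with $\Aa(O)$.
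\item For each local operator $A$, $\int[T_{0\mu}(x),A]\,dx^1=[P_\mu,A]$ as forms on $\DD$.
\end{enumerate}
By B.1, matrix elements of $T_{\mu\nu}(x)$ are smooth and bounded in $x$, and the smeared fields are operators on $\DD$~\cite{FrH}.

We call a local operator \emph{smooth} if its translates are smooth in norm. Smooth operators preserve $\DD$, and commute with $T_{\mu\nu}(x)$ at spacelike separation. For each $O$, the vectors $A\Omega$ with $A\in\Aa(O)$ smooth are dense in $\DD$. Indeed, a continuous functional on $\DD$ becomes bounded on $\HH$ after smearing with translations, and A.2 then applies. Expectation values $\ev{\,\cdot\,}_\psi$ always refer to unit vectors.

\subsection{The central charges}

The two-point function of $T_{vv}$ is the Fourier transform of a locally finite positive measure on $\{p_L,p_R\ge0\}$, homogeneous under boosts. It gives no weight to the edge $p_L=0$, since a homogeneous measure there would be a multiple of $p_R^{-5}dp_R$, and there is no atom at the origin. Hence
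\begin{equation}\label{eq:KL}
\ip\Omega{T_{vv}(u,v)T_{vv}(0)\Omega}=\frac1{48\pi^2}\int_{[0,\infty)}d\mu(s)\int_0^\infty p^3e^{-ipv-isu/p}\,dp
\end{equation}
for a positive measure $\mu$. We define
\begin{equation}
c_L=\mu([0,\infty))\in[0,\infty],
\end{equation}
and define $c_R$ likewise from $T_{uu}$. These are the ultraviolet values of Zamolodchikov's $c$-function~\cite{Zam,CFL}. In a CFT they are the usual central charges.

The same reasoning applies to $T_{uv}$, with $p^{-1}$ in place of $p^3$ and the non-integrable measure $dp_R/p_R$ on the edge. For both components the distribution of $p_L$ is therefore absolutely continuous.

\subsection{Integrals along null lines}

A \emph{cutoff} is a function $\kappa\in C_0^\infty(\RR)$ with $0\le\kappa\le1$ and $\kappa=1$ near $0$. We put $\kappa_R(v)=\kappa(v/R)$. The next lemma, which is close to the argument of~\cite{Verch}, does not require $c_L<\infty$.

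\begin{Lem}\label{lem:null}
(a) For fixed $u$, the matrix elements of $T_{vv}(u,v)$ and $T_{uv}(u,v)$ on $\DD$ tend to zero as $v\to\pm\infty$.

(b) If $\chi\in\DD$ and $A$ is a smooth local operator, then $\ip\chi{T(\kappa_R)A\Omega}\to\ip\chi{PA\Omega}$ as $R\to\infty$.
\end{Lem}
\pf (a) By B.1 and density, it suffices to take vectors $A_1\Omega,A_2\Omega$ with $A_i$ smooth and spacelike to the end of the ray in question. The matrix element is then $\ip{A_2^*A_1\Omega}{T_{\mu\nu}(u,v)\Omega}$, and the Riemann--Lebesgue lemma applies.

(b) The closed form $\ip\chi{[\omega,A]\Omega}$ equals $d\varphi$, where $\varphi=0$ in a left wedge spacelike to $A$. By B.3, $\varphi=\ip\chi{PA\Omega}$ in a right wedge spacelike to $A$. For large $|v|$, the point $(0,v)$ is joined to one of these wedges by a $u$-segment of fixed length. By (a), $\varphi(0,v)$ thus tends to these two values as $v\to-\infty$ and $v\to+\infty$ respectively. Hence
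\[
\ip\chi{[T(\kappa_R),A]\Omega}=-\int\kappa_R'(v)\varphi(0,v)\,dv\longrightarrow\ip\chi{PA\Omega}.
\]
It remains to show that $\ip{A^*\chi}{T(\kappa_R)\Omega}\to0$. By~\eqref{eq:KL}, for $R\ge1$,
\[
\|(1+H)^{-k}T(\kappa_R)\Omega\|^2\le\frac{1}{48\pi^2R^2}\int d\mu(s)\int_0^\infty\frac{p^3|\widehat\kappa(p)|^2}{(1+s/p)^{2k}}\,dp .
\]
The integral is finite by B.1, because $|\widehat\kappa(p)|\le C(1+p)^{-k}$. $\square$

\section{Quantum energy inequalities}\label{sect:QEI}

\subsection{Main result}

For nonnegative Schwartz $G$, Corollary~A.2 of~\cite{FH} states that $\sqrt G$ has a square-integrable weak derivative, and that the integral defining $Q[G]$ is the limit of that for $G+\epsilon$ as $\epsilon\to0^+$.

\begin{Thm}\label{thm:main}
Consider a theory obeying axioms A and B, and a curve $u=\gamma(v)$, where $\gamma$ is smooth and nonincreasing with bounded derivative.

(a) If $c_L<\infty$, then for all nonnegative $G\in\mathscr S(\RR)$ and all unit vectors $\psi\in\DD$,
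\begin{equation}\label{eq:main}
\int G(v)\,\ev{T_{vv}-\gamma'(v)T_{uv}}_\psi\,dv\ \ge\ -\frac{c_L}{12\pi}\int\Big(\frac d{dv}\sqrt{G(v)}\Big)^2dv,
\end{equation}
the fields being evaluated at $(\gamma(v),v)$.

(b) If $c_L<\infty$ and $\gamma$ is constant, then for every such $G$ the right-hand side is the infimum of the left-hand side over $\psi$.

(c) If $c_L=\infty$ and $\gamma$ is constant, the left-hand side is unbounded below for every nonzero, nonnegative $G\in C_0^\infty(\RR)$.

(d) For no $\gamma$ does~\eqref{eq:main} hold for all $G$ and $\psi$ with a constant smaller than $c_L$.
\end{Thm}
\noindent{\em Remarks:} 1) The left-hand side is $\int_\gamma G\ev\omega_\psi$. The same statements hold with $u,v$ exchanged and $c_R$ in place of $c_L$.\\
2) In a CFT the left-hand side does not depend on $\gamma$, and (a) and (b) reduce to~\eqref{eq:FH} and its sharpness.

\medskip
When $c_L<\infty$, Eq.~\eqref{eq:KL} shows that $\xi(f):=T(f)\Omega$ is a vector in $\HH$, with
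\begin{equation}\label{eq:xinorm}
\|\xi(f)\|^2=\frac{c_L}{48\pi^2}\int_0^\infty p^3|\widehat f(p)|^2dp .
\end{equation}
Write $M_a=M(0,a)$. The following proposition is proved in Sect.~\ref{sect:Vir}.

\begin{Prop}\label{prop:V}
Let $c_L<\infty$, and let $h\in C_0^\infty(a,b)$ obey $h>-1$ and
\begin{equation}\label{eq:constraint}
\int\Big(\frac1{1+h}-1\Big)dv=0 .
\end{equation}
Then there is a unitary $V_h\in M_a\cap M_b'$ such that $V_h\Omega,V_h^*\Omega\in D(P)$ and
\[
V_h^*PV_h\Omega=\xi(h)+Q[1+h]\,\Omega .
\]
\end{Prop}

We first extend this identity to other states. Let $\FF=D(P^{1/2})$, in which $\DD$ is dense, and put $N(h)=\|h\|_\infty+\|h'\|_2$.

\begin{Lem}\label{lem:forms}
Let $c_L<\infty$. For real $h\in\mathscr S(\RR)$, the form $T(h)$ extends to $\FF$, and
\begin{equation}\label{eq:Pbound}
\pm T(h)\le C\,N(h)\,(1+P),\qquad P+T(h)+Q[1+h]\ge0\quad\text{if }h>-1 .
\end{equation}
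The unitaries of Prop.~\ref{prop:V} map $\FF$ into itself, and on $\FF$
\begin{equation}\label{eq:VPV}
V_h^*PV_h=P+T(h)+Q[1+h].
\end{equation}
For any $h\in C_0^\infty(-\infty,b)$ with $h>-1$, and any unit vector $\phi\in\FF$,
\begin{equation}\label{eq:trial}
\inf\big\{\ev P_{V\phi}:V\in M_b'\text{ unitary},\ V\phi\in\FF\big\}\le\ev{P+T(h)}_\phi+Q[1+h].
\end{equation}
\end{Lem}
\pf Let $A$ be smooth and localised in $W(0,b)$. Then $V_h$ commutes with $A$ and $[P,A]$, so
\[
PV_hA\Omega=[P,A]V_h\Omega+APV_h\Omega=V_h\big(PA\Omega+A\xi(h)+Q[1+h]A\Omega\big).
\]
This gives~\eqref{eq:VPV} on the vectors $A\Omega$. It extends to $\DD$ by density, because the form of $P$ is closed.

Next we remove the constraint~\eqref{eq:constraint}, by a distant correction similar to that of~\cite{FH}. Fix a nonzero $k\ge0$ in $C_0^\infty(-2,-1)$. Given $h\in C_0^\infty(\RR)$ with $h>-1$, for large $R$ there is $t_R=O(1/R)$ such that, with $k_R=t_Rk(\cdot/R)$, the function $h+k_R$ obeys~\eqref{eq:constraint}. Then $N(k_R)\to0$ and $Q[1+h+k_R]\to Q[1+h]$. Since $\|k_R\|_1$ is bounded, Lemma~\ref{lem:null}(a) gives $\ev{T(k_R)}_\psi\to0$ for $\psi\in\DD$.

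Positivity of $P$ in~\eqref{eq:VPV} now gives the second inequality of~\eqref{eq:Pbound} on $\DD$. Applying it to $\pm h/(2N(h))$ gives the first. Both inequalities extend by continuity to $\FF$ and to Schwartz $h$, and~\eqref{eq:VPV} extends to $\FF$. Finally,~\eqref{eq:trial} follows by taking $V=V_{h+k_R}$ and letting $R\to\infty$. $\square$

\medskip
As $N(\kappa_R)$ is bounded for $R\ge1$, Lemma~\ref{lem:null}(b) now implies
\begin{equation}\label{eq:ANEC}
\ev{T(\kappa_R)}_\phi\to\ev P_\phi\qquad(\phi\in\FF).
\end{equation}
We also need the following form of locality. Let $\psi\in\DD$, let $Y\in M_a'$ be unitary, and suppose $\phi=Y\psi\in\FF$. Then
\begin{equation}\label{eq:loc}
\ev{T(f)}_\phi=\ev{T(f)}_\psi\qquad(f\in C_0^\infty(a,\infty)).
\end{equation}
To see this, take $F(u,v)=g(u)f(v)$, where $g\in C_0^\infty(-\epsilon,0)$ is a probability density. By B.2, $\ip{T_{vv}(F)\chi}\phi=\ip\chi{YT_{vv}(F)\psi}$ for $\chi\in\DD$. The left-hand side is an average of $u$-translates of the form $T(f)$, so it is continuous in $\chi\in\FF$. Let $\chi\to\phi$. Then let $\epsilon\to0$, using strong continuity of the translations on $\FF$.

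\medskip\noindent{\em Proof of Theorem~\ref{thm:main}:} (a) Fix $\psi\in\DD$, and define
\[
E(x)=\inf\big\{\ev P_{Y\psi}:Y\in M(x)'\text{ unitary},\ Y\psi\in\FF\big\}\in[0,\ev P_\psi].
\]
Let $q$ solve $dq=-\ev\omega_\psi$. The numbers $\int_0^\infty\kappa_R'(v)q(0,v)\,dv$ are bounded in $R$, as one sees by integrating by parts and using~\eqref{eq:Pbound}. Restrict $R$ to a sequence along which they converge, and fix the constant in $q$ so that the limit is zero. Since $\partial_uq=\ev{T_{uv}}_\psi$, Lemma~\ref{lem:null}(a) shows that
\begin{equation}\label{eq:qnorm}
\int_0^\infty\kappa_R'(v)q(u,v)\,dv\to0\qquad\text{for every }u .
\end{equation}
Put $\sigma=E-q$.

If $x_2$ is obtained from $x_1$ by decreasing $u$, then $M(x_1)'\subset M(x_2)'$, so $E(x_2)\le E(x_1)$. Thus
\begin{equation}\label{eq:ustep}
\sigma(x_2)-\sigma(x_1)\le\int_{x_1}^{x_2}\ev\omega_\psi .
\end{equation}

Now let $x_i=(u,v_i)$ with $v_1<v_2$. We claim that for every smooth $G>0$ on $[v_1,v_2]$,
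\begin{equation}\label{eq:vstep}
G(v_2)\sigma(x_2)-G(v_1)\sigma(x_1)\le\int_{v_1}^{v_2}\Big[G\ev{T_{vv}}_\psi+\frac{c_L}{12\pi}\Big(\frac{d\sqrt G}{dv}\Big)^2\Big]dv .
\end{equation}
Translation covariance lets us use Lemma~\ref{lem:forms} and Eqs.~\eqref{eq:ANEC},~\eqref{eq:loc} on the line through the $x_i$. By approximation and homogeneity we may suppose that $G$ equals a constant $\lambda$ near $v_1$, and equals $1$ near $v_2$. Extend $G$ by these constants to $\RR$.

Let $\phi=Y\psi$ be a competitor in the definition of $E(x_1)$, and apply~\eqref{eq:trial} to
\[
h_R=(G-1)\kappa_R=(\lambda-1)\kappa_R+(G-\lambda)\kappa_R .
\]
This function is supported in $v<v_2$, and its last term is supported in $v>v_1$. Since $Y\in M(x_2)'$, we obtain with~\eqref{eq:loc}
\[
E(x_2)\le\ev P_\phi+(\lambda-1)\ev{T(\kappa_R)}_\phi+\ev{T((G-\lambda)\kappa_R)}_\psi+Q[1+h_R].
\]
As $R\to\infty$, the first two terms tend to $\lambda\ev P_\phi$ by~\eqref{eq:ANEC}. The third tends to $\int G'q\,dv$, by integration by parts and~\eqref{eq:qnorm}. The fourth tends to $Q[G]$. Taking the infimum over $\phi$ gives
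\[
E(x_2)\le\lambda E(x_1)+\int_{v_1}^{v_2}G'q\,dv+Q[G],
\]
which becomes~\eqref{eq:vstep} after another integration by parts.

Let $G\ge0$ be smooth and supported in $(a,b)$. Approximate the curve over $[a,b]$ by a staircase of null segments, along which $v$ increases or $u$ decreases. On the first kind use~\eqref{eq:vstep} with weight $G+\epsilon$. On the second use~\eqref{eq:ustep}, multiplied by the constant value of $G+\epsilon$. The left-hand sides telescope. Refining the staircase, and using continuity of $\ev\omega_\psi$, we find
\[
\epsilon\big[\sigma(\gamma(b),b)-\sigma(\gamma(a),a)\big]\le\int_{\gamma|_{[a,b]}}(G+\epsilon)\ev\omega_\psi+Q[G+\epsilon].
\]
The limit $\epsilon\to0^+$ gives~\eqref{eq:main}. For Schwartz $G$, apply this to $\kappa_R^2G$ and let $R\to\infty$.

\medskip
(b) Take $\gamma=0$ and fix $\epsilon>0$. Write $G/\epsilon=h+r$ with $h=\kappa_SG/\epsilon$, so that $N(r)\to0$ as $S\to\infty$. Choose $k_R$ for $h$ as in the proof of Lemma~\ref{lem:forms}, and let $\phi=V_{h+k_R}^*\Omega\in\FF$. The left-hand side of~\eqref{eq:VPV} vanishes in the state $\phi$. Hence, for large $R$ and $S$,
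\[
\ev{T(G/\epsilon)}_\phi=-Q[1+h+k_R]-\ev{P+T(k_R-r)}_\phi\le-Q[1+h+k_R]+Q[1+k_R-r],
\]
by~\eqref{eq:Pbound}. As $R\to\infty$ and then $S\to\infty$, the right-hand side tends to $-Q[1+G/\epsilon]$. So the infimum of $\ev{T(G)}$ over $\FF$ is at most $-Q[G+\epsilon]$. It equals the infimum over $\DD$, and we let $\epsilon\to0^+$.

\medskip
(c) Suppose that $T(G)\ge-C$ on $\DD$. By covariance, $T(G((\cdot-a)/s))\ge-C/s$ for all $a$ and all $s>0$. Let $G_\pm$ be positive multiples of translates of $G$, supported in $\pm(0,\infty)$, with $\int G_\pm(w)\,dw/|w|=1$. Then
\[
\kappa(v)=1-\int_1^\infty(G_++G_-)(v/s)\,\frac{ds}s
\]
is a cutoff, and $\kappa_R-\kappa$ is the same integral taken over $[1,R]$. So $T(\kappa_R)-T(\kappa)\ge-C_1$ uniformly in $R$. Lemma~\ref{lem:null}(b) and density give $T(\kappa)\le P+C_1$ on $\DD$.

The function $f=\kappa*G$ is a positive superposition of translates of $\kappa$, and also of translates of $G$. Hence $0\le T(f)+C_2\le C_3(1+P)$. The Cauchy--Schwarz inequality for this positive form gives $|\ip\psi{T(f)\Omega}|\le C_4\|(1+P)^{1/2}\psi\|$ for $\psi\in\DD$. By~\eqref{eq:KL}, this means
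\[
c_L\int_0^\infty\frac{p^3|\widehat f(p)|^2}{1+p}\,dp<\infty,
\]
and therefore $c_L<\infty$.

\medskip
(d) Suppose that~\eqref{eq:main} holds on $\gamma$ with a finite constant $c'$, and translate so that $\gamma(0)=0$. After a boost it holds, with the same constant, on the curve $u=\epsilon\gamma(\epsilon v)$. Letting $\epsilon\to0$ with $G$ and $\psi$ fixed gives the inequality on $u=0$. Then $c_L\le c'$ by (b) and (c). $\square$

\subsection{Applications}

We assume here that $c_L$ and $c_R$ are finite.

\subsubsection{Spatial and worldvolume bounds}

On a line of constant $x^0$ the integrand in~\eqref{eq:main} is $G\ev{T_{0v}}_\psi$. Adding the corresponding bound for $T_{0u}$ gives~\eqref{eq:space}. More generally, let $s^\nu$ be a future-directed causal Schwartz vector field, so that $s^u,s^v\ge0$. Applying the two bounds at each time and integrating gives
\begin{equation}
\int\ev{T_{0\nu}}_\psi s^\nu\,d^2x\ge-\frac1{12\pi}\int\Big[c_L\big(\partial_1\sqrt{s^v}\big)^2+c_R\big(\partial_1\sqrt{s^u}\big)^2\Big]d^2x .
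\end{equation}
The choice $s^u=s^v=F$ bounds the spacetime average $\int F\ev{T_{00}}_\psi\,d^2x$. No mass or coupling constant appears on the right.

\subsubsection{The strengthened QNEC}

Let $c_L>0$. On each line of constant $u$ the function $E$ is monotone, so $\sigma$ is differentiable almost everywhere. At such a point $x_1$, take $\sqrt G=1+k(v-v_1)$ in~\eqref{eq:vstep}, let $v_2\to v_1$, and choose $k=12\pi\sigma(x_1)/c_L$. This proves the second inequality of~\eqref{eq:riccati} almost everywhere.

By~\cite{CF,Faulkner}, $2\pi E$ is minus the $v$-derivative of the relative entropy of the wedge, when that entropy is finite. Thus $2\pi\sigma$ is the quantity usually written as the derivative $S'$ of the entanglement entropy. In that notation the inequality reads $2\pi\ev{T_{vv}}\ge S''+(6/c_L)S'^2$, which is the condition assumed in~\cite{FR}.

\subsubsection{Timelike worldlines}

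Consider the free scalar field $\varphi$ of mass $m>0$. Add $\beta(\partial_\mu\partial_\nu-\eta_{\mu\nu}\Box)\varphi$ to its canonical stress-energy tensor, with $\beta$ real. The axioms hold, and $c_L=c_R=1+12\pi\beta^2$.

For any $L$ and $\alpha$ there is a coherent state in $\DD$, with compactly supported Cauchy data, whose mean field is $\alpha\cosh mx^1$ for $|x^0|+|x^1|<L$. On the segment $x^1=0$, $|x^0|<L$, this state has
\[
\ev{T_{00}}=\tfrac12m^2\alpha^2+\beta m^2\alpha,\qquad\text{and, if }\beta=0,\quad\ev{T_{vv}-T_{uv}}=-\tfrac14m^2\alpha^2 .
\]
By the second formula, the left-hand side of~\eqref{eq:main} is unbounded below on the timelike line $\gamma(v)=v$. By the first, with $\alpha=-\beta\ne0$, the energy density can equal $-\beta^2m^2/2$ for an arbitrarily long time. So the timelike analogue of~\eqref{eq:space}, which holds in every CFT~\cite{FH}, fails here for every finite constant.

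\section{The Virasoro algebra on a null line}\label{sect:Vir}

We now prove Prop.~\ref{prop:V}. If $c_L=0$ we may take $V_h=1$, so let $0<c_L<\infty$. The plan is to find a M\"obius covariant net on the null line, construct pointlike fields from its bounded operators, and use those fields as a domain for $T(f)$.

\subsection{The net on the null line}

Put $\Bb(a,b)=M_a\cap M_b'$, and for a half-line let $\Bb(I)$ be generated by its bounded subintervals. The space $\KK=\overline{\Bb(I)\Omega}$ does not depend on $I$ (cf.~\cite{BLM}). Indeed, let $\chi\perp\Bb(I)\Omega$ and $B\in\Bb(J)$ with $\overline J\subset I$ bounded. Then $\ip\chi{U(g)B\Omega}=0$ for affine maps $g$ near the identity. This extends to all $g$, by analyticity in translations (A.1) and in dilations about the left endpoint of $J$ (A.3).

The algebra $\Bb(0,\infty)\subset M_0$ is invariant under the modular group of $M_0$, so its own modular group on $\KK$ is the dilation group. By Theorem~1.4 of~\cite{GLW}, a local translation-dilation covariant net on $\RR$ with this property, and with cyclic and separating vacuum, extends to a M\"obius covariant local net on $S^1=\RR\cup\{\infty\}$. We call this net $\Cc$. For bounded $I$, restriction to $\KK$ is an isomorphism $\Bb(I)\to\Cc(I)$. Boost-invariant vectors are translation invariant, so $\Cc$ has a unique vacuum.

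We recall some standard facts about such nets~\cite{FJ,GLW}. Haag duality $\Cc(I)'=\Cc(I')$ holds. Write $K(I)=\overline{\Cc(I)_{\rm sa}\Omega}$. For mutually disjoint intervals, locality gives
\begin{equation}\label{eq:three}
\ip{\eta_1}{B\eta_2}=\ip{\eta_2}{B\eta_1}\qquad(\eta_i\in K(I_i),\ B\in\Cc(I_3)).
\end{equation}
Let $L_0,L_{\pm1}$ be the usual M\"obius generators. For a real polynomial $X$ of degree at most two, let $L(X)$ be the generator of the vector field $X\partial_v$, so that $L(1)=P$. Put
\[
\KK^\infty=\bigcap_kD(L_0^k),\qquad\KK_k=\ker(L_0-k),\qquad\ZZ_n=\KK_n\cap\ker L_1 .
\]
The spaces $\KK_k$ may be infinite-dimensional.

Each $a\in\ZZ_n$, $n\ge1$, determines a holomorphic function $\xi_a(z)$ on $\Im z>0$. It is M\"obius covariant of weight $n$, with $\xi_a(i)=a$ and $\|\xi_a(z)\|=(\Im z)^{-n}\|a\|$. Its boundary value can be smeared with smooth densities $f$ of weight $1-n$ on $S^1$, giving $\xi_a(f)\in\KK^\infty$. Polynomials of degree at most $2n-2$ are such densities, and are annihilated. Each $\ZZ_n$ is the complexification of a space of \emph{real} vectors $a$, for which $\xi_a(f)\in K(I)$ whenever $f$ is real and supported in $I$.

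\begin{Lem}\label{lem:ward}
There are real vectors $\ts\in\ZZ_2$ and $\js\in\ZZ_1$ with $\xi(f)=\xi_\ts(f)+\xi_\js(f')$. Let $I_1,I_2\subset S^1$ have disjoint closures, and let $f$ be a real vector field equal to $0$ near $\overline I_1$ and to a M\"obius field $X$ near $\overline I_2$. Then
\begin{equation}\label{eq:ward}
\ip{\xi_\ts(f)}{A\eta}-\ip\eta{A\xi_\ts(f)}=\ip\Omega{AL(X)\eta}\qquad(A\in\Cc(I_1),\ \eta\in K(I_2)\cap\KK^\infty).
\end{equation}
\end{Lem}
\pf Let $f$ be real and supported in $I=(a,b)$. Smooth operators localised in $W'(0,a)$ or $W(0,b)$ commute with the form $T(f)$. Hence $\ip{Y^*\Omega}{\xi(f)}=\ip{\xi(f)}{Y\Omega}$ for all $Y\in M_a'\vee M_b$. It follows that $Y\Omega\mapsto Y\xi(f)$ is a well-defined symmetric operator, whose closure is affiliated with $\Bb(I)$. Truncating its polar decomposition shows that $\xi(f)\in K(I)$.

The lowest weight representations restrict to one and the same irreducible representation of the affine group. By covariance and Schur's lemma,
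\[
\xi(f)=\sum_{n\ge1}\xi_{a_n}(\partial^{2-n}f),\qquad a_n\in\ZZ_n,
\]
where negative powers of $\partial$ are taken in momentum space. The modular objects of $\Cc(I)$ are geometric, so they preserve each isotypic component. Each summand therefore lies in $K(I)$, which forces $a_n$ to be real.

For real $g\in C_0^\infty(\RR)$, a Fourier transform shows that $\Im\ip{\xi_{a_n}(g)}{\xi(f)}$ is a nonzero constant times $\|a_n\|^2\int g^{(n+1)}f$. Let $n\ge3$, and choose $g=v^{n+1}$ near $\overline I$. As $n+1\le2n-2$, we have $\xi_{a_n}(g)=\xi_{a_n}(g-v^{n+1})\in K(I')$. The imaginary part then vanishes by locality. Taking $\int f\ne0$ gives $a_n=0$.

For~\eqref{eq:ward}, first let $I_1,I_2$ be bounded, with $I_1<a<b<I_2$. Let $\theta$ be smooth, equal to $0$ near $(-\infty,a]$ and to $1$ near $[b,\infty)$. By~\eqref{eq:xinorm}, $\xi(\kappa_R)\to0$, and $\xi(\theta\kappa_R)$ converges to a vector $\zeta$. Take smooth operators $A$ in $W'(0,a)$ and $B=B^*$ in $W(0,b)$. By locality,
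\[
\ip{A^*\Omega}{T(\kappa_R)B\Omega}=\ip{\xi(\theta\kappa_R)}{AB\Omega}+\ip{B\Omega}{A\xi((1-\theta)\kappa_R)} .
\]
Lemma~\ref{lem:null}(b) gives $\ip\zeta{A\eta}-\ip\eta{A\zeta}=\ip{PA^*\Omega}\eta$ for $\eta=B\Omega$. This extends by continuity to $\eta\in K(I_2)$. For $\eta\in D(P)$ we may move $P$ onto $\eta$, and then extend to $A\in\Cc(I_1)$ by weak density.

By~\eqref{eq:three}, test functions vanishing near $\overline I_1\cup\overline I_2$ contribute nothing to the left-hand side of~\eqref{eq:ward}. The same holds with $\xi_\js$ in place of $\xi_\ts$, and $(\theta\kappa_R)'$ is such a function for large $R$. This proves~\eqref{eq:ward} for $X=1$. By M\"obius covariance it holds for arbitrary $I_1,I_2$ whenever $X$ has a double zero in the gap following $I_2$. These fields span the M\"obius algebra. $\square$

\medskip
The term $\xi_\js(f')$ does occur, for instance in the example of Sect.~4.2.3.

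\subsection{Pointlike fields}

The next result holds for any M\"obius covariant local net with unique vacuum. The scaling construction is due to Fredenhagen and J\"or\ss~\cite{FJ}. What we add is the energy bound, which comes from Lemma~\ref{lem:app}.

\begin{Prop}\label{prop:fields}
For each $n\ge1$ there is a dense subspace $\ZZ_n^0\subset\ZZ_n$ with the following property. To each $a\in\ZZ_n^0$ there corresponds, linearly, a M\"obius covariant field $\phi_a$ of weight $n$ on $\KK^\infty$, with $\phi_a(h)\Omega=\xi_a(h)$. Its modes obey $\|\phi_{a,m}|_{\KK_k}\|\le C_a(1+k+|m|)^{2n}$. If $\supp h\subset I$, there are $B^{(l)}\in\Cc(I)$, smooth under rotations, with $B^{(l)}\chi\to\phi_a(h)\chi$ in $\KK^\infty$ for every $\chi\in\KK^\infty$.
\end{Prop}
\pf In this proof smoothness refers to the M\"obius group. Let $\Pi_N$ project onto $L_0\le N$. For $B\in\Cc(-1,1)$, let $B_\delta$ be its image under $v\mapsto\delta v$. By Lemma~\ref{lem:app}, $\Pi_NB_\delta\Pi_N$ is holomorphic in $\delta$, and bounded uniformly in $N$ for $|\delta|\le1/(8N^2)$. Its Taylor coefficients define forms $b_k$ on finite-energy vectors.

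Suppose $b_0=\dots=b_{k-1}=0$. Then
\begin{equation}\label{eq:uniform}
\|\Pi_N\,\delta^{-k}B_\delta\,\Pi_N\|\le C_kN^{2k}\|B\|\qquad(0<\delta<1,\ N\ge1).
\end{equation}
This follows from the Schwarz lemma when $\delta\le1/(8N^2)$, and from $\|B_\delta\|=\|B\|$ otherwise. Hence $b_k=\lim_{\delta\to0}\delta^{-k}B_\delta$ is a continuous form on $\KK^\infty$. It is \emph{localised at $0$}, in that it commutes with the smooth elements of $\Cc(I)$ when $0\notin\overline I$. These elements generate a dense subspace of $\KK^\infty$ from $\Omega$, as in Sect.~3.1. A form localised at $0$ is therefore determined by its action on $\Omega$.

Let $A$ be smooth and localised in a compact subinterval of $(-1,1)$. Let $\mathsf C$ be the Casimir operator, acting by commutators, and put
\[
B=\prod_{m=1}^{n-1}\big(\mathsf C-m(m-1)\big)\big(A-\ev A_\Omega\big).
\]
Then $B\Omega$ has no component of lowest weight below $n$.

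For $a'\in\ZZ_m$, the function $\varphi(y)=\ip{\xi_{a'}(\overline y)}{B\Omega}$ is holomorphic for $\Im y<0$. By locality it continues across the arc $|y|>1$, and $y^{2m}\varphi(y)$ is holomorphic at $\infty$. By the uniform boundedness principle, its value there is $\ip{a'}{a^{(m)}}$ for some $a^{(m)}\in\ZZ_m$. Thus
\[
\ip{\xi_{a'}(\overline y)}{B_\delta\Omega}=\delta^{-m}\varphi(y/\delta)=\delta^my^{-2m}\ip{a'}{a^{(m)}}+O(\delta^{m+1}).
\]
By induction, $b_k\Omega=0$ and hence $b_k=0$ for $k<n$. Comparison with the two-point function shows that $b_n\Omega=\xi_a(0)$, where $a$ is a fixed nonzero multiple of $a^{(n)}$. Let $\ZZ_n^0$ be the space of vectors $a$ obtained in this way.

To prove density, let $a'\in\ZZ_n$ be orthogonal to $\ZZ_n^0$. Applying small M\"obius transformations to $A$ shows that $\varphi$ vanishes on an arc around $\infty$, and so vanishes identically. On the weight $n$ component, $B\Omega$ is a nonzero multiple of $A\Omega$. Hence $a'\perp A\Omega$ for all such $A$, and $a'=0$.

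If $g$ fixes $0$, then $U(g)b_nU(g)^*=g'(0)^nb_n$, because both forms are localised at $0$ and agree on $\Omega$. So the transforms of $b_n$ define a covariant field $\phi_a$, and the same uniqueness shows that it depends linearly on $a$. The mode bound follows from~\eqref{eq:uniform}. For $B^{(l)}$, take the rotations of $\delta^{-n}B_\delta$ averaged against $h$, with $\delta\to0$. Its matrix block from $\KK_k$ to $\KK_{k'}$ converges in norm, and is bounded by $C|\widehat h(k'-k)|(1+k+k')^{2n}$. Dominated convergence completes the proof. $\square$

\subsection{Commutation relations}

Let $\alpha,\beta\in\{\ts,\js\}$, with weights $d_\alpha,d_\beta$. For $f$ supported in $I$, there is an operator
\begin{equation}\label{eq:minimal}
\alpha(f)B\Omega=B\xi_\alpha(f)\qquad(B\in\Cc(I')),
\end{equation}
which is symmetric when $f$ is real. We establish the relations
\begin{align}
i[\ts(f),\ts(g)]&=\ts(f'g-fg')+\gamma_2\int f'''g,\nonumber\\
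i[\ts(f),\js(g)]&=-\js(fg'),\qquad\qquad i[\js(f),\js(g)]=\gamma_1\int f'g,\label{eq:comm}
\end{align}
with constants $\gamma_1,\gamma_2$, following the pattern of the L\"uscher--Mack theorem~\cite{LM}. We say that they hold \emph{weakly} if they hold in matrix elements, with the left factor of each product moved onto the bra vector.

\begin{Lem}\label{lem:weak}
For real $f,g$ supported in $I$, the relations~\eqref{eq:comm} hold weakly on $\Cc(I')\Omega$.
\end{Lem}
\pf By covariance we may take $I$ bounded. The weak commutator between $B_1\Omega$ and $B_2\Omega$ is
\[
C_B(f,g)=i\ip{\xi_\alpha(f)}{B\xi_\beta(g)}-i\ip{\xi_\beta(g)}{B\xi_\alpha(f)},\qquad B=B_1^*B_2 .
\]
Both sides of the asserted identities are weakly continuous in $B$. So we may assume that $B$ is localised away from the closure of an interval containing the supports, and is a convolution of an operator with a test function over small translations.

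The distribution $C_B$ has finite order, and by~\eqref{eq:three} it is supported on the diagonal. Thus $C_B(f,g)=\sum_l\int O_l\,f^{(l)}g$, a finite sum. The $O_l$ are smooth because $B$ is a convolution.

Contract $f$ and $g$ towards a point $y$ by a factor $\lambda$. This is equivalent to expanding $B$ about $y$, which drives its localisation to the point $\infty$ and makes it converge weakly to $\ev B_\Omega$. Hence
\[
\sum_l\lambda^{1-l}\Big(O_l(y)\int f^{(l)}g+o(1)\Big)=\lambda^{2-d_\alpha-d_\beta}\big(\ev B_\Omega C_1(f,g)+o(1)\big).
\]
Working down from the highest order, $O_l=0$ for $l>d_\alpha+d_\beta-1$, and $O_{d_\alpha+d_\beta-1}$ is $\ev B_\Omega$ times its vacuum value.

For $\alpha=\beta=\js$, antisymmetry then forces $O_0=0$. For $\alpha=\ts$, apply~\eqref{eq:ward} with $\eta=\xi_\beta(g)$ and $f=X$ near $\supp g$. We have
\[
iL(X)\xi_\beta(g)=\xi_\beta\big((d_\beta-1)X'g-Xg'\big).
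\]
The choices $X=1,v,v^2$ fix $O_0,O_1,O_2$ at the values required by~\eqref{eq:comm}. $\square$

\medskip
We next pass to a rotation-invariant domain. Let $\mathscr W$ be the span of $\Omega$ and all $\xi_a(h)$ with $a\in\ZZ_n^0$, $n\ge1$. It meets each $\KK_k$ in a dense subspace.

\begin{Lem}\label{lem:W}
There are symmetric operator-valued distributions $\ts,\js:\mathscr W\to\KK^\infty$ on $S^1$, whose $m$-th modes lower $L_0$ by $m$. They obey~\eqref{eq:comm} weakly, and $\ts(X)=L(X)$ for M\"obius fields $X$. If $\supp f\subset I$ and $\supp h\subset I'$, they agree on $\xi_a(h)$ with the closure of~\eqref{eq:minimal}.
\end{Lem}
\pf We use formal series in the circle coordinate, normalised so that $\phi_a(z)\Omega=e^{zL_{-1}}a$. The distribution $\phi_a(h)\xi_\alpha(f)$ has generating series
\[
\phi_a(z)e^{wL_{-1}}\alpha=e^{wL_{-1}}\phi_a(z-w)\alpha,
\]
since $[L_{-1},\phi_a(z)]=\partial_z\phi_a(z)$. The series $\phi_a(z)\alpha$ has a pole of order at most $r=n+d_\alpha$. Multiplication by $(z-w)^r$ therefore gives a power series $S(z,w)$. Its component in $\KK_k$ is a homogeneous polynomial of degree $k$, with coefficients polynomially bounded in $k$ by Prop.~\ref{prop:fields}. Define
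\[
\alpha(w)\,e^{zL_{-1}}a=(z-w)^{-r}S(z,w),
\]
expanded in nonnegative powers of $z$, and put $\alpha(f)\Omega=\xi_\alpha(f)$. The coefficient of $z^l$ in $\KK_k$ is polynomially bounded in $k$ and $l$. This defines $\alpha(f)\xi_a(h)\in\KK^\infty$ as a distribution in $f$ and $h$, depending on $h$ only through $\xi_a(h)$.

The two expansions agree after multiplication by $(z-w)^r$. So for disjoint supports,
\[
\alpha(f)\xi_a(h)=\phi_a(h)\xi_\alpha(f)=\lim_lB^{(l)}\xi_\alpha(f),\qquad\xi_a(h)=\lim_lB^{(l)}\Omega .
\]
This proves the last assertion. It also transfers symmetry and Lemma~\ref{lem:weak} to pairs of vectors $\xi_{a_i}(h_i)$ with $\supp h_i\subset I'$.

In each $h_i$, the difference between the two sides of such an identity is a distribution with one-sided Fourier series. It vanishes on an arc, and hence vanishes identically. A partition of unity then removes the restriction on the supports of $f$ and $g$.

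Finally, since $\xi_\ts(X)=0$, Eq.~\eqref{eq:ward} says that
\[
\ip{\ts(f)\chi_1}{\chi_2}+\ip{\chi_1}{\ts(X-f)\chi_2}=\ip{\chi_1}{L(X)\chi_2}
\]
for $\chi_i=B_i\Omega$ with $B_i\in\Cc(I_i)$ smooth under rotations. The same two steps extend this to $\mathscr W$, and give $\ts(X)=L(X)$. $\square$

\subsection{Energy bounds and integration}

The following induction is adapted from Goodman and Wallach~\cite{GW}. It needs only the weak relations. For $m>0$ and $\chi\in\mathscr W\cap\KK_k$, they read
\begin{align*}
\|\ts_{-m}\chi\|^2&=\|\ts_m\chi\|^2+\Big(2mk+\frac{c_2}{12}(m^3-m)\Big)\|\chi\|^2,\\
\|\js_{-m}\chi\|^2&=\|\js_m\chi\|^2+c_1m\|\chi\|^2,
\end{align*}
with constants $c_1,c_2\ge0$. By symmetry and density, the norm of $\alpha_m$ on $\mathscr W\cap\KK_k$ is at most that of $\alpha_{-m}$ on $\mathscr W\cap\KK_{k-m}$. It is zero for $k<m$. Induction on $k$ gives
\begin{equation}\label{eq:linear}
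\|\alpha_m\chi\|\le C(1+|m|)^{3/2}\|(1+L_0)\chi\|
\end{equation}
for all $m\ne0$. The bound is clear for $\ts_0=L_0$. For $\js_0$, take $m=k+1$ in the mixed relation. For $\chi,\chi'\in\mathscr W\cap\KK_k$ it gives
\[
m|\ip{\chi'}{\js_0\chi}|\le\|\ts_{-m}\chi'\|\,\|\js_{-m}\chi\|\le Cm^2\|\chi'\|\,\|\chi\|,
\]
so~\eqref{eq:linear} holds in this case too.

The fields therefore extend to $\KK^\infty$ and leave it invariant, and~\eqref{eq:comm} holds there as operator identities. For real $f\in C_0^\infty(\RR)$ put $\mathsf T(f)=\ts(f)+\js(f')$. Then $\mathsf T(f)\Omega=\xi(f)$, and
\begin{equation}\label{eq:Vir}
i[\mathsf T(f),\mathsf T(g)]=\mathsf T(f'g-fg')-\frac{c_L}{24\pi}\int f'''g\,dv,\qquad i[P,\mathsf T(f)]=-\mathsf T(f').
\end{equation}
The central term is a multiple of $\int f'''g$ by~\eqref{eq:comm}, and its coefficient is fixed by~\eqref{eq:xinorm}.

By~\eqref{eq:linear}, both $\mathsf T(f)$ and $[L_0,\mathsf T(f)]$ map $D(L_0^{k+1})$ continuously to $D(L_0^k)$ for every $k$. Under these conditions $\mathsf T(f)$ is essentially self-adjoint on every core for $L_0$, and $e^{is\mathsf T(f)}$ acts differentiably on $\KK^\infty$ \cite[Sect.~2]{TL}.

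Suppose $\supp f\subset I$. The vectors $\Omega$ and $\xi_a(h)$, with $\supp h\subset I'$, span a core for $L_0$, again because one-sided Fourier series cannot vanish on an arc. By Lemma~\ref{lem:W}, the closure of the symmetric operator $B\Omega\mapsto B\xi(f)$, $B\in\Cc(I')$, agrees with $\mathsf T(f)$ on this core. So it is the self-adjoint closure of $\mathsf T(f)$. It commutes with $\Cc(I')$, and hence $e^{is\mathsf T(f)}\in\Cc(I)$.

Put $\mathsf T(\lambda+g)=\lambda P+\mathsf T(g)$ for constants $\lambda$. Let $\rho$ be the flow of $f\partial_v$ at time $s$, and let $V=e^{is\mathsf T(f)}$. Integrating~\eqref{eq:Vir} gives, on $\KK^\infty$,
\begin{equation}\label{eq:law}
V\mathsf T(G)V^*=\mathsf T\big((\rho'G)\circ\rho^{-1}\big)-\frac{c_L}{24\pi}\int\{\rho,v\}\,G\,dv\qquad(G\in\RR+C_0^\infty(\RR)),
\end{equation}
where $\{\rho,v\}=-2\sqrt{\rho'}\,(1/\sqrt{\rho'})''$ is the Schwarzian derivative. This law is preserved under composition. The group of compactly supported diffeomorphisms of an open interval is simple~\cite{Thurston}, so it is generated by flows. Every such diffeomorphism $\rho$ of $I$ is therefore implemented, as in~\eqref{eq:law}, by a unitary $V\in\Cc(I)$ with $V\KK^\infty=\KK^\infty$.

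\medskip\noindent{\em Proof of Prop.~\ref{prop:V}:} Let $G=1+h$. By~\eqref{eq:constraint}, there is a compactly supported diffeomorphism $\rho$ of $(a,b)$ with $\rho'=1/G$. For this choice the right-hand side of~\eqref{eq:law} is $P-Q[G]$. Hence $V^*PV=P+\mathsf T(h)+Q[G]$ on $\KK^\infty$. Apply this to $\Omega$, and let $V_h$ be the unitary in $\Bb(a,b)$ which restricts to $V$. $\square$

\appendix
\section{Matrix elements of shrinking observables}

We use the notation of Sect.~5.2. Constants in this appendix are universal.

\begin{Lem}\label{lem:app}
For $B\in\Cc(-1,1)$ and $N\ge1$, the function $\delta\mapsto\Pi_NB_\delta\Pi_N$ extends holomorphically to $|\delta|<1/4$. Its norm is at most $C\|B\|$ for $|\delta|\le1/(8N^2)$.
\end{Lem}
\pf Let $\|B\|=1$. Take real unit vectors $a_i\in\ZZ_{n_i}$, allowing $n_i=0$ with $\xi_\Omega(z)=\Omega$, and put $n=n_1+n_2$. For $0<r\le1/4$ define
\[
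\Phi_r(x,y)=\begin{cases}\ip{\xi_{a_1}(\overline y)}{B_r\xi_{a_2}(x)},&\Im x>0>\Im y,\\ \ip{\xi_{a_2}(\overline x)}{B_r\xi_{a_1}(y)},&\Im x<0<\Im y.\end{cases}
\]
On both domains $|\Phi_r|\le|\Im x|^{-n_2}|\Im y|^{-n_1}$. By~\eqref{eq:three}, the boundary values agree near the real points $(x_0,y_0)=\pm(1,-1)$. The edge-of-the-wedge theorem~\cite{Rudin} extends $\Phi_r$ to polydiscs about these points, of a universal radius $4t$.

To bound the extension, let $|s_1|,|s_2|\le1/2$, and restrict $\Phi_r$ to the analytic disc
\[
x=x_0+t\,\frac{\lambda+s_1}{1+s_1\lambda},\qquad y=y_0-t\,\frac{\lambda+s_2}{1+s_2\lambda},\qquad|\lambda|\le1 .
\]
On $|\lambda|=1$, the imaginary part of each fraction is $(1-|s_i|^2)\Im\lambda/|1+s_i\lambda|^2$. This has the sign of $\Im\lambda$, and modulus at least $|\Im\lambda|/3=|1-\lambda^2|/6$. The maximum principle for $(1-\lambda^2)^n\Phi_r$ gives
\[
|\Phi_r(x_0+ts_1,y_0-ts_2)|\le(6/t)^n .
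\]
So $\Phi_r$ is holomorphic and bounded by $C^n$ on a fixed neighbourhood of the circle $\{(\zeta,-\zeta):|\zeta|=1\}$.

For $z_1,z_2$ in a fixed small disc about $i$, define
\[
F(re^{i\vartheta})=e^{-in\vartheta}\,\Phi_r(z_2e^{-i\vartheta},\overline z_1e^{-i\vartheta}).
\]
Dilation covariance shows that $F$ is holomorphic for $0<|\delta|<1/4$. It is bounded by $C^n$, so the singularity at $0$ is removable. For $\delta>0$ it equals $\ip{\xi_{a_1}(z_1)}{B_\delta\xi_{a_2}(z_2)}$.

For $a\in\ZZ_m$, $m\ge1$, we have
\[
e^{wL_{-1}}a=(1+w)^{-2m}\,\xi_a\Big(i\,\frac{1-w}{1+w}\Big),\qquad\frac{\|L_{-1}^la\|^2}{l!^2}=\binom{2m+l-1}{l}\|a\|^2\ge\|a\|^2 ,
\]
with a suitable phase convention for $L_{-1}$. By Cauchy's formula, each unit vector in $L_{-1}^l\ZZ_m$ is a superposition of vectors $\xi_a(z)$ of the kind just treated, with total weight at most $C^{m+l}$. The range of $\Pi_N$ is the orthogonal sum of $\mathbb C\Omega$ and $O(N^2)$ such spaces, with $m+l\le N$. Hence $\Pi_NB_\delta\Pi_N$ is holomorphic for $|\delta|<1/4$, with norm at most $e^{CN}$.

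On $[0,1/4)$ its norm is at most $1$. In the disc slit along this segment, the outer circle has harmonic measure $O(|\delta|^{1/2})$ as seen from $\delta$. The two-constants theorem therefore bounds the norm by $\exp(C'N|\delta|^{1/2})$, which proves the lemma. $\square$

\end{document}
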